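\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{{\triangleleft}}
\newcommand{\trr}{{\triangleright}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A finite-size criterion for spectral gaps\\ without frustration-freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a finite-size criterion for the spectral gap of an arbitrary translation-invariant nearest-neighbor quantum spin chain. For $\ell$ large in terms of the local dimension, if the rings with between $\ell$ and $\ell^3$ sites have unique ground states and gaps at least $(\log\ell)^{-1/6}$, then all longer rings are uniformly gapped. This answers, for periodic chains, a question of Gosset and Mozgunov, and it makes the spectral gap problem for periodic chains semi-decidable. We also show that the logarithmic threshold is optimal up to its exponent.
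\end{abstract}

\section{Introduction}

A finite-size criterion deduces a spectral gap in the thermodynamic limit from the spectra of finitely many finite systems. The prototype is due to Knabe \cite{K}: a frustration-free spin chain is gapped as soon as the gap of one finite segment exceeds a universal threshold. Gosset and Mozgunov \cite{GM} found the optimal inverse-square scaling of this threshold, Anshu \cite{A} obtained it in every dimension, and Lemm and Xiang \cite{LX} did so with good constants. These results, like the martingale method \cite{N} and the semidefinite certificates of \cite{RK}, need the ground states to minimize each interaction term separately. Most Hamiltonians are frustrated, and Gosset and Mozgunov asked whether a threshold exists for them as well \cite[Section 1]{GM}.

The evidence since then has been mixed. The spectral gap is undecidable in two dimensions \cite{CPW}. It is also undecidable for open chains, and for rings whose lengths are restricted to be coprime to a fixed integer \cite{BCLP}. The bulk gap of an infinite chain cannot be computed from below \cite{X}. On the positive side, the recent proof of the Haldane gap \cite{O1} and its extensions \cite{G,Lu} rest on a finite-size criterion which tolerates frustration. Its input consists of partition functions, and it requires a Hermitian spatial transfer matrix. \textit{The purpose of this paper is to show that no structural assumption on the interaction is needed in one dimension, provided that the finite systems are rings.}

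Our main result, Theorem \ref{thm:main}, bounds the gaps of all long rings from below by the gaps of finitely many short ones, minus a threshold that tends to zero. The resulting condition is necessary and sufficient for a uniform gap. The proof replaces Knabe's squaring of the Hamiltonian by a procedure for cutting one ring into two at small energy cost.

The threshold is an inverse power of $\log\ell$, whereas critical chains such as the transverse-field Ising model would suggest $1/\ell$. Our second result, Theorem \ref{thm:lower}, shows that the logarithm cannot be avoided.

\section{Setup and main results}

Let $d\geq2$ and let $h$ be any Hermitian operator on $\C^d\otimes\C^d$ with $\|h\|\le1$. For $n\geq3$, the Hamiltonian of the ring with $n$ sites is
$$
H_n=\sum_{u\in\Z_n}h_{u,u+1}\qquad\text{on }(\C^d)^{\otimes n}.
$$
On-site terms can be absorbed into $h$. We write $E_n$ for the lowest eigenvalue of $H_n$, and $\gamma_n$ for the difference between its two lowest eigenvalues, counted with multiplicity. Thus $\gamma_n>0$ means that the ground state is unique. In that case we denote it by $\Omega_n$. We set
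$$
\Gamma_\ell=\min_{\ell\le n\le\ell^3}\gamma_n,\qquad \gamma_\infty=\liminf_{L\to\infty}\gamma_L,
$$
and we call the chain \emph{gapped} if $\gamma_\infty>0$.

\subsection{Finite-size criterion for general spin chains}

Suppose for the moment that $h$ is a projector and that the chain is frustration-free. The known criteria then bound the gap above the ground space of a long ring by $c_\ell(\gamma_\ell^{\mathrm{open}}-t_\ell)$, where $\gamma_\ell^{\mathrm{open}}$ is the gap of a segment with $\ell$ bonds. The following local gap thresholds $t_\ell$ are available.
\begin{itemize}
\item Knabe \cite{K} obtained $t_\ell=1/\ell$.
\item Gosset and Mozgunov \cite{GM} obtained $t_\ell=6/((\ell+1)(\ell+2))$.
\item On $\Z^D$, Anshu \cite{A} obtained $t_\ell=O(\ell^{-2})$, and Lemm and Xiang \cite{LX} obtained $t_\ell\sim5(6/5)^D\ell^{-2}$.
\end{itemize}
Our main result applies to every $h$.

\begin{thm}[Main result]\label{thm:main}
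For every $d$ there is a computable number $\ell_0(d)$ such that the following holds for all $h$ as above. If $L\geq\ell\geq\ell_0(d)$, then
\begin{equation}\label{eq:main}
\gamma_L\geq\Gamma_\ell-t_\ell,\qquad t_\ell=(\log\ell)^{-1/6}.
\end{equation}
If $\Gamma_\ell\geq t_\ell$, then in fact $\gamma_L\geq\Gamma_\ell-1/\ell$.
\end{thm}

\begin{cor}\label{cor:main}
We have
\begin{equation}\label{eq:sup}
\gamma_\infty=\lim_{\ell\to\infty}\Gamma_\ell=\sup_{\ell\geq\ell_0(d)}(\Gamma_\ell-t_\ell).
\end{equation}
In particular, the chain is gapped if and only if $\Gamma_\ell>t_\ell$ for some $\ell\geq\ell_0(d)$. For $h$ with computable entries, the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is an algorithm which produces lower bounds converging to $\gamma_\infty$, and hence one which halts exactly when the chain is gapped.
\item Given a rational $g>0$ and the promise that either $\gamma_n\geq g$ for all $n$ or $\gamma_\infty=0$, it is decidable which alternative holds.
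\end{enumerate}
\end{cor}

\begin{proof}
By definition $\liminf\Gamma_\ell=\gamma_\infty$, and \eqref{eq:main} gives $\Gamma_\ell\le\gamma_\infty+t_\ell$. This proves \eqref{eq:sup} and (i). For (ii), choose $\ell\geq\ell_0(d)$ with $t_\ell<g/2$. Then either $\Gamma_\ell\geq g$ or $\Gamma_\ell<g/2$.
\end{proof}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The promise problem in Corollary \ref{cor:main}(ii) is undecidable for open chains and for rings of length coprime to a fixed integer \cite[Theorem 1 and Lemma 27]{BCLP}. So it matters both that $\Gamma_\ell$ refers to rings, unlike the local gap of \cite{K,GM}, and that it involves a full range of lengths. The bulk gap of \cite{X} is a different quantity, defined through infinite-volume ground states.
\item By grouping sites into unit cells, the theorem extends to finite-range interactions, to periodically modulated chains and to cylinders of fixed width. Lengths are then counted in unit cells.
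\item There is no analog for two-dimensional tori. Let each site be vacant or carry a tile from an aperiodic set \cite{B} together with a free qubit. Charge $1$ for each mismatch and for each tile next to a vacancy, and $-\ell^{-7}$ for each tile. All tori of side at most $\ell^3$ have gap at least $1-1/\ell$. Large tori can be tiled up to a seam, so their ground states contain tiles and are degenerate.
\end{enumerate}
\end{rmk}

\subsection{Discussion}

For a classical chain, a criterion of this kind follows from the pigeonhole principle. A configuration on a long ring shows the same letter at two places. Cutting there and reconnecting gives two shorter rings with the same total energy. If the energy is small, then the short rings are in their ground states.

A quantum state cannot be cut in this way, and the proof supplies substitutes for the three steps. First, if swapping two distant intervals has a large enough expectation value, then reconnecting the ring at their ends costs little energy (Lemma \ref{lm:swap}). Second, imaginary time evolution makes intervals sufficiently pure (Lemma \ref{lm:pure}), and the quantum de Finetti theorem then finds two that match. It follows that a low-energy state contains a long stretch of the ground state of a shorter ring, although only with small amplitude (Lemma \ref{lm:stretch}). Third, inside this stretch the ring can be cut almost exactly (Lemma \ref{lm:glue}), so that the losses in the gap are summable over all lengths.

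Several tools are borrowed. The energy filters go back to Hastings \cite{H}. The comparison of two gapped ground states in Lemma \ref{lm:glue} is an instance of the principle that local perturbations act locally, see \cite{DS}. The proof of Lemma \ref{lm:entropy} adapts two ideas from the proof of the area law in \cite[Section 3]{O2}: optimizing a product of operators on nested regions, and bounding the effect of conjugation on the energy to second order. There they are applied to a gapped ground state, and here to a semigroup, with no gap assumed.

\begin{rmk}
The number $\ell_0(d)$ produced by the proof is far too large for numerical use. For concrete models with a Hermitian transfer matrix, the criterion of \cite{O1} remains the practical tool. We also do not treat degenerate ground states.
\end{rmk}

\subsection{Optimality of the logarithmic threshold}

Gosset and Mozgunov observed that a threshold for frustrated chains would have to be at least of order $1/\ell$. In fact it has to be much larger.

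\begin{thm}[Main result on optimality]\label{thm:lower}
There are absolute constants $d$ and $c>0$ such that for every sufficiently large $\ell$ there is a Hermitian $h$ on $\C^d\otimes\C^d$ with $\|h\|\le1$ and
$$
\gamma_n\geq c(\log\ell)^{-4}\quad\text{for }3\le n\le\ell^3,\qquad\gamma_L=0\quad\text{for all sufficiently large }L.
$$
\end{thm}

For this local dimension, the optimal threshold in \eqref{eq:main} therefore lies between $c(\log\ell)^{-4}$ and $(\log\ell)^{-1/6}$. We leave the exact exponent open.

\section{Proof of Theorem \ref{thm:main}}

\subsection{The one-step gap bound}

The theorem follows by induction from the next statement.

\begin{prop}[One-step gap bound]\label{prop:step}
Let $L$ be sufficiently large in terms of $d$, and let $\gamma\geq(\log L)^{-1/6}$. Assume that $\gamma_n\geq\gamma$ for all $\lfloor L^{1/3}\rfloor\le n<L$. Then, with $N=\lfloor L^{3/4}\rfloor$,
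\begin{equation}\label{eq:step}
\gamma_L\geq\min\left\{\gamma,\ \gamma_N-L^{-2/3},\ \gamma_{L-N}-L^{-2/3}\right\}.
\end{equation}
\end{prop}

We prove this in Subsections \ref{ss:filters}--\ref{ss:prop}, where its assumptions are in force, and we carry out the induction in Subsection \ref{ss:induction}. Note that $\gamma\le4$. Indeed, some one-site unitary has expectation zero in $\Omega_n$, and it affects only two terms of $H_n$. We use the parameters
\begin{equation}\label{eq:parameters}
\lambda=\log L,\quad a=\lfloor L^{1/3}\rfloor,\quad x=\lceil\lambda^{3/4}\rceil,\quad r=\lceil\lambda^{0.95}\rceil,\quad s=\lambda^{0.56},\quad\delta=e^{-\lambda^{0.57}}.
\end{equation}
Constants $C,c>0$ depend only on $d$, and all of them are computable. A quantity is \emph{negligible} if it is at most $C\exp(-L^c)$. We write $\approx$ for equality up to a negligible error in norm, using the trace norm for density matrices. Negligible quantities stay negligible under square roots and under multiplication by fixed powers of $L$. A unit vector has \emph{sharp energy} $E$ if its spectral support lies within negligible distance of $E$.

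\subsection{Reconnections and energy filters}\label{ss:filters}

Let $H$ be the sum of the terms $h_{u,u+1}$ over a disjoint union of oriented rings. The \emph{reconnection} of $H$ at two disjoint bonds $(u,u+1)$ and $(u',u'+1)$ is
$$
K=H-h_{u,u+1}-h_{u',u'+1}+h_{u,u'+1}+h_{u',u+1}.
$$
It splits one ring into two or joins two rings into one, and $H$ is in turn a reconnection of $K$.

Let $K$ be $H$ or a reconnection of $H$. For $g(y)=\int\check g(t)e^{ity}\,dt$, define
$$
g_{K,H}(A)=\int\check g(t)\,e^{itK}Ae^{-itH}\,dt.
$$
If $H\psi=E\psi$, then $g_{K,H}(A)\psi=g(K-E)A\psi$.

Suppose that $\|A\|\le1$ and that $A$ and $K-H$ are supported in a set $X$. The \emph{truncations at radius $R$}, denoted by $H^\circ$ and $K^\circ$, keep only the terms supported within distance $R$ of $X$. The Lieb--Robinson bound \cite{LR,NS} and Duhamel's formula give
\begin{equation}\label{eq:LR}
\big\|e^{itK}Ae^{-itH}-e^{itK^\circ}Ae^{-itH^\circ}\big\|\le C|X||t|\,e^{C|t|-R}.
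\end{equation}
For $K=H$ this is the usual form of the bound. The general case follows because $Y(t)=e^{itK}e^{-itH}$ solves $Y'=iY\,e^{itH}(K-H)e^{-itH}$. Now assume that $|\check g(t)|\le M\exp(-|\gamma t|^{0.99})$. Splitting the time integral at $|t|=R/(2C)$, we find
\begin{equation}\label{eq:local}
\|g_{K,H}(A)\|\le CM\gamma^{-1},\qquad
\|g_{K,H}(A)-g_{K^\circ,H^\circ}(A)\|\le CM|X|\gamma^{-2}e^{-(\gamma R)^{0.98}}.
\end{equation}

We fix three nonnegative bump functions of Gevrey class, with $\|\chi_j^{(n)}\|_\infty\le C^{n+1}(n!)^{1.01}$ for all $n$:
\begin{itemize}
\item $\chi_0$ is even, has integral one and is supported in $[-\frac1{10},\frac1{10}]$;
\item $\chi_1\le1$ equals one on $[-1,\frac1{20}]$ and is supported in $[-2,\frac1{10}]$;
\item $\chi_2\le1$ equals one on $[-\frac1{10},\frac1{10}]$ and is supported in $[-\frac12,\frac12]$.
\end{itemize}
Repeated integration by parts shows that
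\begin{equation}\label{eq:gevrey}
\Big|\int\chi_j(y)e^{-i\zeta y}\,dy\Big|\le C\exp\big(2|\Im\zeta|-|\zeta|^{0.99}\big),\qquad\zeta\in\C.
\end{equation}

We also use exponential clustering \cite{HK,NS}. For $a\le n<L$, the connected correlation in $\Omega_n$ of two operators of norm one at distance $R$ is at most $Cn\gamma^{-1}e^{-c\gamma R}$. Expanding in matrix units, the marginals of $\Omega_n$ on two intervals $I,I'$ of equal length at distance $R$ satisfy
\begin{equation}\label{eq:cluster}
\|\rho_{I\cup I'}-\rho_I\otimes\rho_{I'}\|_1\le Cn\gamma^{-1}d^{4|I|}e^{-c\gamma R}.
\end{equation}

\subsection{The swap inequality}

Let $H$ live on a union of rings of length at least $a$. Let $I$ and $I'$ be intervals of equal length between $x$ and $2x$, at distance at least $a/2$ from each other. Let $F$ be the unitary that swaps them, preserving the order of the sites. Let $K$ be the reconnection of $H$ at the two bonds that enter $I$ and $I'$ from the left.

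Set $f(y)=\gamma^{-1}\chi_0(y/\gamma)$ and $\theta(y)=\int_y^\infty f$. With $Y(t)=e^{itK}e^{-itH}$, define
\begin{equation}\label{eq:V}
V=\frac12-\int\check f(t)\,\frac{Y(t)-1}{it}\,dt.
\end{equation}
If $H\psi=E\psi$, then $V\psi=\theta(K-E)\psi$. Therefore
\begin{equation}\label{eq:Venergy}
V\text{ maps the spectral subspace }\{H\le E\}\text{ into }\{K\le E+\gamma/10\}.
\end{equation}
Since $\|Y(t)-1\|\le4|t|$, both bounds in \eqref{eq:local} hold for $V$ with $M=C$, by the same argument. Let $V^\circ$ be given by \eqref{eq:V} with $H$ and $K$ truncated at radius $r$.

\begin{lm}\label{lm:swap}
We have $F\le2\delta+\delta^{-1}V^*V$. The same holds with $V^\circ$ in place of $V$.
\end{lm}

\begin{proof}
Conjugation by $F$ reconnects $H$ at both ends of the intervals. Thus $FHF=K+\Delta$ and $FKF=H+\Delta$, where $\Delta$ is the change caused by the reconnection at the right ends. Hence
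$$
FY(t)^*F=e^{it(K+\Delta)}e^{-it(H+\Delta)}.
$$
As $\check f$ is real, it follows that $1-FV^*F$ is the operator \eqref{eq:V} for the pair $(K+\Delta,H+\Delta)$. This pair has the same truncation at radius $x-2$ as the pair $(K,H)$. We have $\gamma x\geq\lambda^{7/12}$ and $0.98\cdot\frac7{12}>0.57$, so \eqref{eq:local} gives
$$
\|1-V-FV^*F\|\le\delta/2,\qquad\|V-V^\circ\|\le\delta/4.
$$
Multiplying by $F$, we obtain $F\le\delta+FV+V^*F$, and likewise for $V^\circ$. Finally, $FV+V^*F\le\delta+\delta^{-1}V^*V$ by the operator Cauchy--Schwarz inequality.
\end{proof}

\subsection{Low-energy states with little entanglement}

In two independent copies of a state, $F$ measures the purity of the marginal on $I$. This can be as small as $d^{-|I|}$, while Lemma \ref{lm:swap} is useful only above $2\delta$. The next lemma closes this gap. It needs no spectral assumption. We write $S$ for the von Neumann entropy.

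\begin{lm}\label{lm:entropy}
Let $H=H_n$, let $X_0$ be an interval with $|X_0|+2w+2\le n$, and let $X_j$ be its $j$-neighborhood. Let $A$ be a rank-one projection on the Hilbert space of $X_0$, and let $0\neq v_0=Av_0$ with $\|v_0\|\le1$. For $\beta\geq0$, set $v=e^{-\beta(H-E_n)}v_0$ and let $\nu_j$ be the marginal of $v/\|v\|$ on $X_j$. Then, for every $p\geq4$,
\begin{equation}\label{eq:entropy}
\frac1w\sum_{j=1}^wS(\nu_j)\le2w\log d+\frac{16d^2\beta}p+\frac pw\log\frac1{\|v\|}.
\end{equation}
\end{lm}

\begin{proof}
For a positive definite operator $\rho$ on the ring, define
$$
\mathcal M(\rho)=\inf\ (\tr T\rho T^*)^{1/2}\prod_{j=1}^w\|B_j\|_p,\qquad T=B_w^{-1}\cdots B_1^{-1}.
$$
Here $B_j$ ranges over the invertible operators on the Hilbert space of $X_j$, and $\|\cdot\|_p$ is the Schatten norm on that space. Taking polar decompositions and absorbing each unitary factor into the next $B_j$, we may assume that $B_j>0$ and $\tr B_j^p=1$. Then all $B_j$ are contractions, so $\|T\|\geq\|B_j^{-1}\|$ for each $j$, and the infimum is attained.

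\textit{Step 1: Minimizers.} Fix such a minimizer. Let $\sigma=T\rho T^*/\tr(T\rho T^*)$, let $\sigma_j$ be its marginal on $X_j$, and put $T_j=B_w^{-1}\cdots B_{j+1}^{-1}$. We claim that $\sigma_j=B_j^p$ for all $j$.

Suppose this is known for all indices larger than $j$. Then these $B_i$ commute with $\sigma_i$, and we can remove them one at a time, starting with $B_w$, to get
\begin{equation}\label{eq:peel}
\tr(\sigma\,T_jGT_j^{-1})=\tr(\sigma G)\qquad\text{for every $G$ supported in }X_{j+1}.
\end{equation}
Replace $B_j$ by $B_je^{tG}$, with $G$ supported in $X_j$, and differentiate at $t=0$. Minimality gives $\Re\tr(\sigma T_jGT_j^{-1})=\Re\tr(B_j^pG)$. Since $G$ is arbitrary, \eqref{eq:peel} yields $\sigma_j=B_j^p$. The claim follows by downward induction.

\textit{Step 2: Energy.} Consider one term $h'$ of $H$. If its support misses $X_w$, then it commutes with $T$. Otherwise let $X_j$, $j\geq1$, be the first region that it meets. By \eqref{eq:peel},
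$$
\tr(\sigma\,Th'T^{-1})=\varphi(1/p),\qquad\varphi(z)=\tr(\sigma\,\sigma_j^{-z}h'\sigma_j^z).
$$
The function $\varphi$ is constant unless $h'$ crosses the boundary of $X_j$, which happens for $2w$ terms in total.

A crossing term is a sum of $d^2$ products $G\otimes G'$ of contractions, with $G$ inside and $G'$ outside $X_j$. The map $G'\mapsto G''=\sigma_j^{-1/2}\tr_{X_j^c}(\sigma G')\sigma_j^{-1/2}$ is positive and unital, so $\|G''\|\le1$. The product contributes $\tr(G''\sigma_j^{1/2-z}G\sigma_j^{1/2+z})$ to $\varphi(z)$. By H\"older's inequality, $|\varphi(z)|\le d^2$ for $|\Re z|\le\frac12$. Moreover, $\varphi$ is real on the imaginary axis, so $\Re\varphi'(0)=0$. Cauchy's estimates give
$$
|\Re\varphi(1/p)-\varphi(0)|\le d^2\sum_{m\geq2}(2/p)^m\le8d^2/p^2.
$$
Summing over all terms and using $H\geq E_n$, we get
\begin{equation}\label{eq:conj}
\Re\tr\big(\sigma\,T(H-E_n)T^{-1}\big)\geq-16d^2w/p^2.
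\end{equation}

\textit{Step 3: Upper bound.} For $\eta>0$, let $\rho_t=e^{-t(H-E_n)}(|v_0\rangle\langle v_0|+\eta)e^{-t(H-E_n)}$. The function $t\mapsto\log\mathcal M(\rho_t)$ is continuous. Use the minimizer at time $t$ as a competitor at later times. By \eqref{eq:conj}, the upper right derivative of this function is at most $16d^2w/p^2$.

At $t=0$, take $B_j=A+\eta'(1-A)$, so that $Tv_0=v_0$ and $\|B_j\|_p\to d^{2j/p}$ as $\eta'\to0$. Letting first $\eta$ and then $\eta'$ tend to zero, we obtain
\begin{equation}\label{eq:Mupper}
\limsup_{\eta\to0}\log\mathcal M(\rho_\beta)\le\frac{w(w+1)\log d}p+\frac{16d^2w\beta}{p^2}.
\end{equation}

\textit{Step 4: Lower bound.} Let $B_j>0$ with $\tr B_j^p=1$. Put $R_0=1$ and $R_j=B_1\cdots B_j^2\cdots B_1$, so that $T^*T=R_w^{-1}$. The operator $R_{j-1}^{-1/2}R_jR_{j-1}^{-1/2}$ is unitarily equivalent to $B_j^2$.

We use the Golden--Thompson inequality in the form $\tr e^{q(G+G')}\le\tr(e^{G'/2}e^Ge^{G'/2})^q$, valid for Hermitian $G,G'$ and $q>0$ \cite{Ar,HP}. On $X_j$ it gives $\tr\exp\big(\frac p2(\log R_j-\log R_{j-1})\big)\le1$. By the Gibbs variational principle,
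$$
-\tr\nu_j(\log R_j-\log R_{j-1})\geq\frac2pS(\nu_j).
$$
Summing over $j$ and applying Jensen's inequality,
$$
\log\frac{\|Tv\|^2}{\|v\|^2}\geq-\frac{\langle v,\log R_w\,v\rangle}{\|v\|^2}\geq\frac2p\sum_{j=1}^wS(\nu_j).
$$
Since $\rho_\beta\geq|v\rangle\langle v|$, this shows that $\log\mathcal M(\rho_\beta)\geq\log\|v\|+\frac1p\sum_jS(\nu_j)$. Comparison with \eqref{eq:Mupper} proves \eqref{eq:entropy}.
\end{proof}

\begin{lm}\label{lm:pure}
Let $a\le n\le L$, and let $\Psi$ have sharp energy $E\in[E_n,E_n+\gamma]$ for $H=H_n$. Then there are an interval $I$ with $x\le|I|\le2x$, a rank-one projection $\Pi$ on its Hilbert space, and an operator $O$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $O$ maps $\{H\le y\}$ into $\{H\le y+\gamma/10\}$ for every $y$.
\item $\|O\|\le e^{Cx}$, and $\|O-O^\circ\|\le\exp(-\lambda^{0.76})$ for an operator $O^\circ$ supported within distance $r$ of $I$.
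\item $\|O\Psi\|\geq\frac12d^{-x}$ and $\|\Pi O\Psi\|^2\geq e^{-s}\|O\Psi\|^2$.
\end{enumerate}
In particular, for $a\le n<L$, the marginal $\rho_I$ of $\Omega_n$ on some such interval satisfies $\tr\rho_I^2\geq e^{-2s}$.
\end{lm}

\begin{proof}
Take an interval $X_0$ of length $x$ and a rank-one projection $A$ on it with $\langle\Psi,A\Psi\rangle\geq d^{-x}$. Put
$$
\beta=60\gamma^{-1}x\log d,\qquad g(y)=e^{-\beta y}\chi_1(y/\gamma),\qquad O=g_{H,H}(A).
$$
The support of $\chi_1$ gives (i). By \eqref{eq:gevrey}, the bounds \eqref{eq:local} hold with $M=Ce^{2\beta\gamma}=Cd^{120x}$. Since $(\gamma r)^{0.98}\geq\lambda^{0.767}$, this gives (ii).

Let $v=e^{-\beta(H-E)}A\Psi$. Then $\langle\Psi,v\rangle\approx\langle\Psi,A\Psi\rangle$, so $\|v\|\geq\frac34d^{-x}$. We have $O\Psi\approx\chi_1((H-E)/\gamma)v$ and $H-E\geq-\gamma$. Hence
\begin{equation}\label{eq:Ov}
\|O\Psi-v\|\le2e^{-\beta\gamma/20}=2d^{-3x}.
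\end{equation}
The vector $e^{-\beta(H-E_n)}A\Psi$ is a multiple of $v$ and has norm at least $e^{-\beta\gamma}\|v\|\geq d^{-62x}$. We apply Lemma \ref{lm:entropy} to it with $w=\lceil\lambda^{5/9}\rceil$ and $p=\lambda^{13/36}$. As $\beta\le C\lambda^{11/12}$, each term on the right of \eqref{eq:entropy} is at most $C\lambda^{5/9}$.

So some marginal $\nu_j$ has entropy at most $C\lambda^{5/9}$, and therefore an eigenvalue at least $\exp(-C\lambda^{5/9})$. Let $I=X_j$ and let $\Pi$ project onto a corresponding eigenvector. Since $\frac59<0.56$, (iii) follows from \eqref{eq:Ov}.

If $n<L$ and $\Psi=\Omega_n$, then $O\Omega_n$ is a multiple of $\Omega_n$ by (i). Then (iii) says that $\tr\Pi\rho_I\geq e^{-s}$.
\end{proof}

\subsection{Gluing gapped rings}

A \emph{block} is an interval of $2\lfloor a/5\rfloor$ sites. Its \emph{interior} is obtained by removing the two end sites. For $a\le n<L$, let $\omega_n$ be the marginal of $\Omega_n$ on a block. It does not depend on the position of the block, because $\Omega_n$ is unique. Put $\omega=\omega_a$ and $\eps=E_a/a$.

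\begin{lm}\label{lm:glue}
\begin{enumerate}[label=(\roman*)]
\item For all $a^2\le n<L$ we have $\omega_n\approx\omega$ and $E_n\approx n\eps$.
\item There is a unitary $U$ on the interiors of a pair of blocks with the following property. Place the two blocks disjointly on any union of rings with Hamiltonian $H$, and let $K$ be the reconnection at their central bonds. Then $Z=KU-UH$ is supported on the two blocks, and $Z\psi\approx0$ for every unit vector $\psi$ whose marginal on them is $\approx\omega\otimes\omega$.
\end{enumerate}
\end{lm}

\begin{proof}
\textit{Step 1: Joining two rings.} Let $m,n\geq a$ with $m+n<L$, and suppose that $\|\omega_m-\omega_n\|_1\le1/L$. Let $H$ be the Hamiltonian of two rings of lengths $m$ and $n$, and let $K=H_{m+n}$ be a reconnection. Their ground states are $\Phi=\Omega_m\otimes\Omega_n$ and $\Omega=\Omega_{m+n}$. We claim that the marginals of $\Phi$ and $\Omega$ outside the interiors of the two blocks centered at the reconnected bonds differ by a negligible amount $\eta$, uniformly in $m$ and $n$.

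Choose the length of $I$ by Lemma \ref{lm:pure} applied to $\Omega_m$. Then $\langle\Phi,F\Phi\rangle\geq e^{-2s}-1/L\geq3\delta$, and Lemma \ref{lm:swap} gives
\begin{equation}\label{eq:theta}
\|\theta(K-E_m-E_n)\Phi\|=\|V\Phi\|\geq\delta.
\end{equation}
In particular, $E_{m+n}\le E_m+E_n+\gamma/10$.

Next choose the length of $I$ by Lemma \ref{lm:pure} applied to $\Omega$. By \eqref{eq:cluster}, $\langle\Omega,F\Omega\rangle\geq3\delta$. The same argument with $H$ and $K$ interchanged gives $E_m+E_n\le E_{m+n}+\gamma/10$. Consequently $\theta(K-E_m-E_n)$ annihilates all excited states of $K$, and \eqref{eq:theta} shows that $\mu=\langle\Omega,\Phi\rangle$ satisfies $|\mu|\geq\delta$.

Let $Q=g_{K,H}(1)$ with $g=\chi_2(\cdot/\gamma)$. Both $H$ and $K$ have gap at least $\gamma$, and their ground energies differ by at most $\gamma/10$. Hence $Q\Phi=\mu\Omega$ and $Q^*\Omega=\bar\mu\Phi$. For every operator $G$ it follows that
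$$
\mu\big(\langle\Omega,G\Omega\rangle-\langle\Phi,G\Phi\rangle\big)=\langle\Omega,[G,Q]\Phi\rangle.
$$
By \eqref{eq:local}, the right side is negligible if $\|G\|\le1$ and $G$ is supported outside the two interiors. Since $|\mu|\geq1/L$, the claim follows.

\textit{Step 2: Proof of (i).} Each of the two rings contains a block disjoint from the interiors. So Step 1 shows that $\omega_{m+n}$ is within $\eta$ of both $\omega_m$ and $\omega_n$.

By induction on $j$, $\omega_{ja}$ is within $\eta$ of $\omega_a$, and $\omega_{j(a+1)}$ is within $\eta$ of $\omega_{a+1}$, as long as the lengths stay below $L$. Taking the length $a(a+1)$ gives $\|\omega_a-\omega_{a+1}\|_1\le2\eta$. Every $n\geq a^2$ is a sum of copies of $a$ and $a+1$. Adding one summand at a time, we get $\|\omega_n-\omega\|_1\le3\eta$ for $n<L$. The errors do not accumulate, because each new marginal is compared directly with $\omega_a$ or $\omega_{a+1}$. Since $E_n/n$ is the expectation of one bond term in $\omega_n$, also $E_n\approx n\eps$.

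\textit{Step 3: Proof of (ii).} Apply Step 1 with $m=n=a$. By Uhlmann's theorem \cite{U}, there is a unitary $U$ on the two interiors with $U\Phi\approx\Omega$. As $E_{2a}\approx2E_a$, we have $Z\Phi\approx0$.

The operator $Z=(K-H)U+[H,U]$ involves only terms inside the two blocks. It is therefore the same operator wherever the blocks are placed, and $\|Z\|\le Ca$. The marginal of $\Phi$ on the blocks is $\omega\otimes\omega$. So $\tr[(\omega\otimes\omega)Z^*Z]\approx0$, which proves (ii).
\end{proof}

From now on $H=H_L$, and $\tau$ is the translation of $\Z_L$ by one site. For $u\in\Z_L$, let $K_u$ be the reconnection of $H$ at the bonds starting at $u$ and $u+N$. It describes two rings of lengths $N$ and $L-N$, and both lengths exceed $a^2$. Let $U_u$ and $Z_u=K_uU_u-U_uH$ be the corresponding operators from Lemma \ref{lm:glue}(ii). We define
$$
\Theta_u=U_u^*(\Omega_N\otimes\Omega_{L-N}),
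$$
where the vector in brackets is the ground state of $K_u$. We choose phases so that $\Theta_u=\tau^u\Theta_0$ for $0\le u<L$.

\begin{lm}\label{lm:reference}
We have $H\Theta_0\approx L\eps\,\Theta_0$ and $\tau\Theta_0\approx z\Theta_0$ for some $|z|=1$. In particular, $E_L\le L\eps$ up to a negligible error.
\end{lm}

\begin{proof}
Start from the ground state of $K_0$ and join its two rings by Lemma \ref{lm:glue}(ii). This gives a unit vector $\Xi$ with $H\Xi\approx L\eps\,\Xi$.

Let $u$ be $\lfloor L/2\rfloor$ or $\lfloor L/2\rfloor+1$. The blocks at $u$ and $u+N$ lie in the longer ring and are untouched by the joining. By \eqref{eq:cluster} and Lemma \ref{lm:glue}(i), the marginal of $\Xi$ on them is $\approx\omega\otimes\omega$. Thus $Z_u\Xi\approx0$, and so $K_uU_u\Xi\approx L\eps\,U_u\Xi$.

Since $K_u$ has ground energy $\approx L\eps$ and gap at least $\gamma$, it follows that $\Xi\approx\Theta_u$ up to a phase. This holds for two consecutive values of $u$, which proves both assertions.
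\end{proof}

\subsection{Translation-invariant low-energy states}

The next lemma is the quantum version of the pigeonhole step. It excludes a competing phase that is invisible on the shorter rings.

\begin{lm}\label{lm:stretch}
Let $\Psi$ be an eigenvector of $\tau$ with sharp energy $E\in[E_L,E_L+\gamma]$. Then there are an interval $J\subset\Z_L$ of length $n$, with $L^{0.9}-1\le n<L$, and a contraction $B$ supported within distance $\lambda$ of the two ends of $J$, such that
$$
\|PB\Psi\|\geq1/L,\qquad P=|\Omega_n\rangle\langle\Omega_n|_J\otimes1.
$$
\end{lm}

\begin{proof}
Take $I,\Pi,O,O^\circ$ from Lemma \ref{lm:pure}, and let $W$ be the $(r+1)$-neighborhood of $I$. Its Hilbert space has dimension $D=L^{o(1)}$. Let $k=\lfloor L^{0.1}\rfloor$. For $1\le i\le k$, let $I_i,W_i,O_i$ be the translates of $I,W,O$ by $i\lfloor L/k\rfloor$.

For $i\neq j$, let $K_{ij}$ and $V_{ij}$ be the reconnection and the operator \eqref{eq:V} for the intervals $I_i$ and $I_j$. The operator $B=V^\circ(O^\circ\otimes O^\circ)$ acts on two copies of $W$, and we write $B_{ij}$ for its copy on $W_i\cup W_j$. By \eqref{eq:local} and Lemma \ref{lm:pure}(ii),
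\begin{equation}\label{eq:Bij}
\|B\|\le e^{Cx},\qquad\|B_{ij}-V_{ij}O_iO_j\|\le\exp(Cx-\lambda^{0.76})\le d^{-4x}.
\end{equation}

\textit{Step 1: Finding a matching pair.} Let $\sigma$ be any density matrix on $W$, and put $\sigma'=O^\circ\sigma O^{\circ*}$. By Lemma \ref{lm:swap},
$$
(\tr\Pi\sigma')^2\le\tr\big[(\sigma'_I)^2\big]=\tr F(\sigma'\otimes\sigma')\le2\delta(\tr\sigma')^2+\delta^{-1}\tr B(\sigma\otimes\sigma)B^*.
$$
Taking square roots,
\begin{equation}\label{eq:pointwise}
\tr\Pi\sigma'\le\sqrt{2\delta}\,\tr\sigma'+\delta^{-1/2}\big(\tr B(\sigma\otimes\sigma)B^*\big)^{1/2}.
\end{equation}

The quantum de Finetti theorem \cite{CKMR} states that the two-body marginal of a permutation-invariant density matrix on $(\C^D)^{\otimes k}$ is within $CD^2/k$, in trace norm, of $\int\sigma\otimes\sigma\,d\mathfrak m(\sigma)$ for some probability measure $\mathfrak m$. We apply it to the marginal of $\Psi$ on $W_1\cup\dots\cup W_k$, averaged over all permutations of the windows. By translation invariance, the one-body marginal of this state is the marginal of $\Psi$ on $W$.

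Integrate \eqref{eq:pointwise} against $\mathfrak m$ and use the concavity of the square root. Since $D$, $\delta^{-1}$, $\|O^\circ\|$ and $\|B\|$ are all at most $L^{o(1)}$, we obtain
$$
\|\Pi O^\circ\Psi\|^2\le\sqrt{2\delta}\,\|O^\circ\Psi\|^2+\delta^{-1/2}\max_{i\neq j}\|B_{ij}\Psi\|+L^{-1/20+o(1)}.
$$
We have $\sqrt\delta\ll e^{-s}$. So by Lemma \ref{lm:pure}(ii) and (iii), the left side exceeds the first term on the right by at least $\frac18e^{-s}d^{-2x}$. Hence there are $i\neq j$ with
\begin{equation}\label{eq:match}
\|B_{ij}\Psi\|\geq d^{-3x}.
\end{equation}

\textit{Step 2: Counting the energy.} The Hamiltonian $K_{ij}$ describes two rings of lengths $n$ and $L-n$, both at least $L^{0.9}-1$. Let $P$ and $P'$ project onto their respective ground states.

By Lemma \ref{lm:pure}(i) and \eqref{eq:Venergy}, the vector $V_{ij}O_iO_j\Psi$ lies in $\{K_{ij}\le E+0.4\gamma\}$. By Lemmas \ref{lm:glue}(i) and \ref{lm:reference},
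$$
E+0.4\gamma<E_n+E_{L-n}+2\gamma.
$$
So the two rings cannot both be excited, that is, $(1-P)(1-P')V_{ij}O_iO_j\Psi=0$. With \eqref{eq:Bij} and \eqref{eq:match}, this shows that $\|PB_{ij}\Psi\|$ or $\|P'B_{ij}\Psi\|$ is at least $\frac12d^{-3x}$. We let $J$ consist of the sites of that ring and divide $B_{ij}$ by its norm.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}\label{ss:prop}

Suppose that \eqref{eq:step} fails. Then $\gamma_L<\gamma$ and $\gamma_L<\gamma'-L^{-2/3}$, where $\gamma'=\min\{\gamma_N,\gamma_{L-N}\}$.

\textit{Step 1: A competing state.} We first find an eigenvector $\Psi$ of $\tau$ with sharp energy $E\in[E_L,E_L+\gamma_L]$ and
\begin{equation}\label{eq:orth}
\langle\Theta_u,\Psi\rangle\approx0\qquad\text{for all }u\in\Z_L.
\end{equation}
The modulus of this scalar product does not depend on $u$, so we may take $u=0$. Let $\Psi_0,\Psi_1$ be orthonormal joint eigenvectors of $H$ and $\tau$ with energies $E_L$ and $E_L+\gamma_L$. Let $\eta>0$ be a negligible bound for both errors in Lemma \ref{lm:reference}.

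If $|\langle\Theta_0,\Psi_i\rangle|\le\sqrt\eta$ for some $i$, take $\Psi=\Psi_i$. Otherwise both energies are within $\sqrt\eta$ of $L\eps$, and both eigenvalues of $\tau$ are within $\sqrt\eta$ of $z$. These eigenvalues are $L$-th roots of unity, so they coincide. We then take a unit vector $\Psi\perp\Theta_0$ in the span of $\Psi_0$ and $\Psi_1$.

\textit{Step 2: Cutting inside $J$.} Let $J,n,B,P$ be given by Lemma \ref{lm:stretch}, and put $\xi=B^*PB\Psi$. Then
\begin{equation}\label{eq:xi}
\|\xi\|\le1,\qquad\langle\Psi,\xi\rangle\geq L^{-2}.
\end{equation}
Let $u$ be a midpoint of $J$. The blocks at $u$ and $u+N$ lie in $J$, at distance at least $n/3$ from its ends. By \eqref{eq:cluster} and Lemma \ref{lm:glue}, $\|Z_uP\|=\|Z_u\Omega_n\|$ is negligible.

Let $K$ be the reconnection of $H$ that closes $J$ into a ring. It commutes with $P$, so
$$
e^{itH}\xi=\big(e^{itH}B^*e^{-itK}\big)\,P\,e^{itK}B\Psi.
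$$
Let $|t|\le L^{0.8}$. By \eqref{eq:LR}, the operator in brackets is negligibly close to one supported within distance $n/4$ of the ends of $J$, and the latter commutes with $Z_u$. Hence $Z_ue^{itH}\xi\approx0$. Since
$$
\frac d{dt}\,e^{-itK_u}U_ue^{itH}\xi=-ie^{-itK_u}Z_ue^{itH}\xi,
$$
we conclude that $U_ue^{itH}\xi\approx e^{itK_u}U_u\xi$ for all $|t|\le L^{0.8}$.

Now let $g(y)=\chi_2(L^{2/3}y)$. By \eqref{eq:gevrey}, the integral of $|\check g|$ over $|t|>L^{0.8}$ is negligible. Therefore
\begin{equation}\label{eq:intertwine}
U_u\,g(H-E)\xi\approx g(K_u-E)U_u\xi.
\end{equation}

\textit{Step 3: Contradiction.} The first excited energy of $K_u$ is $E_N+E_{L-N}+\gamma'\approx L\eps+\gamma'$. By Lemma \ref{lm:reference} and our assumption, $E\le L\eps+\gamma'-L^{-2/3}$ up to a negligible error. As $g$ vanishes above $\frac12L^{-2/3}$, the right side of \eqref{eq:intertwine} is a multiple of the ground state of $K_u$.

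Thus $g(H-E)\xi\approx\alpha\Theta_u$ for some $|\alpha|\le1$. Since $g(H-E)\Psi=\Psi$, we get from \eqref{eq:orth} that
$$
\langle\Psi,\xi\rangle=\langle\Psi,g(H-E)\xi\rangle\approx\alpha\langle\Psi,\Theta_u\rangle\approx0.
$$
This contradicts \eqref{eq:xi} and proves Proposition \ref{prop:step}.\qed

\subsection{Induction over the length and conclusion}\label{ss:induction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma_\ell<t_\ell$, then \eqref{eq:main} is trivial. So assume that $\Gamma_\ell\geq t_\ell$. We show by induction that $\gamma_n\geq\Gamma(n)$ for all $n\geq\ell$, where
$$
\Gamma(n)=\Gamma_\ell-\frac1\ell+\min\Big\{\frac1\ell,\ \frac1{2n^{1/3}}\Big\}.
$$
This function is nonincreasing and at most $\Gamma_\ell$, so the claim holds for $n\le\ell^3$.

Let $L>\ell^3$ and assume the claim for $\ell\le n<L$. We have $\lfloor L^{1/3}\rfloor\geq\ell$. For large $\ell$ we also have $\Gamma(L)\geq t_\ell-1/\ell\geq(\log L)^{-1/6}$. Hence Proposition \ref{prop:step} applies with $\gamma=\Gamma(L)$. Since $L-N\geq\max\{N,\ell^3/8\}$,
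$$
\min\{\gamma_N,\gamma_{L-N}\}\geq\Gamma(L-N)\geq\Gamma(L)+\frac N6L^{-4/3}\geq\Gamma(L)+L^{-2/3}.
$$
So \eqref{eq:step} gives $\gamma_L\geq\Gamma(L)$, which closes the induction. In particular, $\gamma_L\geq\Gamma_\ell-1/\ell\geq\Gamma_\ell-t_\ell$ for all $L\geq\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

The notation of this section is independent of \eqref{eq:parameters}, and all constants are absolute. As in the size-driven transitions of \cite{BCLPW}, a trivial phase competes with a phase of long period. Here the second phase consists of cells of length $s=\lceil3\log_2\ell\rceil$ that carry a binary counter. We use history states in the manner of \cite{GI}, and we select the cell length energetically, an idea from \cite{BCLP}.

\subsection{Construction of the interaction}

Each site is either vacant, which is a single state, or occupied. An occupied site $u$ carries a color (black or white), four bits $m_u,a_u,b_u,c_u$, a particle track and two checking tracks. All terms will be diagonal in the occupation, the color and the bits, so we may regard these classical data as fixed. A \emph{cell} is a maximal interval of occupied sites of one color. A fully occupied ring of one color has no cells.

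On the tracks we use \emph{moves}. A move replaces a two-site configuration $\pi$ by $\pi'$ and contributes the nonnegative term $(|\pi\rangle-|\pi'\rangle)(\langle\pi|-\langle\pi'|)$. On a set of configurations that is closed under the moves and their inverses, these terms sum to the graph Laplacian.

\textit{Classical terms.} We charge $1$ for each bond between a vacant and an occupied site. We also charge $1$ for each violation of the following rules:
\begin{itemize}
\item $m_u=1$ exactly at the first site of each cell;
\item $c_u=1$ at the first site of a cell, and $c_{u+1}=b_uc_u$ inside a cell;
\item $a_u=b_u+c_u\pmod2$.
\end{itemize}
In a cell of length $s$, the last two rules say that the binary numbers $a$ and $b$ satisfy $a=b+1\pmod{2^s}$.

\textit{Particle track.} The legal words in a cell are $\trr\cdots\trr\,{\bullet}\,\tl\cdots\tl$, where either run may be empty. Legality is a condition on neighboring letters and on the first and last letter, and we charge $2$ for each violation. We include the move ${\bullet}\,\tl\to\trr\,{\bullet}$ inside cells. We charge $1$ if $\bullet$ is on the first site of the cell and $1$ if it is on the last.

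On legal words this is the Dirichlet Laplacian. So a cell of length $y$ has lowest energy $\eps(y)=2-2\cos\frac\pi{y+1}\le2$. We add $-\eps'(s)\geq cs^{-3}$ for each occupied site and $s\eps'(s)-\eps(s)$ for each bond at which a cell begins. The lowest energy of a cell becomes
\begin{equation}\label{eq:cell}
\eps(y)-\eps(s)-\eps'(s)(y-s).
\end{equation}
Since $\eps''(y)\geq c(y+1)^{-4}$ for $y\geq1$, this vanishes for $y=s$ and is at least $cs^{-4}$ for all other integers $y\geq1$.

\textit{Checking tracks.} For the first track, a \emph{box} is a maximal interval of occupied sites containing no bond from a white site to a black one. For the second track the colors are interchanged. On a fully occupied ring with both colors, any two consecutive cells form a box of one of the tracks.

A legal configuration in a box consists of a \emph{rod} and a \emph{head}. They are recorded by two words
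$$
\trr\cdots\trr\,[\,{-}\cdots{-}\,]\,\tl\cdots\tl\qquad\text{and}\qquad\trr\cdots\trr\,\mathsf H\,\tl\cdots\tl,
$$
and the head must lie on the rod, that is, on a bracket or a dash. The head $\mathsf H$ is either $\mathsf L$ or $\mathsf R_\alpha$ with $\alpha\in\{0,1\}^2$. Legality is again a nearest-neighbor condition, and we charge $1$ for each violation. The following moves act on bonds inside a box.
\begin{enumerate}[label=(\alph*)]
\item A head $\mathsf R_\alpha$ on the left bracket or on a dash steps to the right.
\item A head $\mathsf R_\alpha$ on the right bracket at a site $z$ with $\alpha=(m_z,b_z)$ steps to the right together with the bracket, and becomes $\mathsf L$.
\item A head $\mathsf L$ on the right bracket or on a dash steps to the left.
\item A head $\mathsf L$ on the left bracket at a site $y$, followed by a dash, steps to the right together with the bracket, and becomes $\mathsf R_\alpha$ with $\alpha=(m_{y+1},a_{y+1})$.
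\end{enumerate}
These moves and their inverses preserve legality. Finally, we charge $1$ in each of three situations:
\begin{itemize}
\item $\mathsf R_\alpha$ is on the left bracket at $y$ and $\alpha\neq(m_y,a_y)$;
\item $\mathsf R_\alpha$ is on the right bracket at $z$ and $\alpha\neq(m_z,b_z)$;
\item $\mathsf L$ is on a rod without dashes.
\end{itemize}
All terms above act on one site or on two neighboring sites. Their norms and the local dimension are bounded independently of $s$.

\begin{lm}\label{lm:check}
Let the box $\{1,\dots,2s\}$ consist of two cells of length $s$ that obey the classical rules. If $a_y=b_{y+s}$ for all $1\le y\le s$, then the lowest energy of its checking track is zero. Otherwise it is at least $cs^{-4}$.
\end{lm}

\begin{proof}
The span of the illegal configurations is invariant and has energy at least $1$. A legal configuration has at most one successor and at most one predecessor. Each round trip of the head shifts the rod by one site to the right. So the legal configurations decompose into paths with at most $Cs^2$ vertices. A path without a charged vertex has a state of energy zero. On a path with a charged vertex, the energy is at least $cs^{-4}$ by the one-dimensional Poincar\'e inequality.

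Consider a path without a charged vertex. Its first vertex has no predecessor, so it has a head $\mathsf R_\alpha$ on the left bracket at site $1$. Likewise, its last vertex has a head $\mathsf R_{\alpha'}$ on the right bracket at site $2s$. Let $j\geq1$ be the initial distance between the brackets. The successive rightward sweeps show that
$$
(m_y,a_y)=(m_{y+j},b_{y+j}),\qquad1\le y\le2s-j.
$$
Taking $y=1$ gives $m_{1+j}=1$, so $j=s$. Conversely, if $a_y=b_{y+s}$ for all $y\le s$, then the path starting with $j=s$ and $\alpha=(m_1,a_1)$ has no charged vertex.
\end{proof}

\subsection{Energy estimates and conclusion}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The completely vacant state has energy zero. Fix any other classical data on a ring of length $n\le\ell^3$. We claim that the energy is at least $cs^{-4}$.

The classical terms, the checking terms and the cell energies \eqref{eq:cell} are all nonnegative. A fully occupied ring of one color has energy at least $-n\eps'(s)$. So the claim holds unless the ring is fully occupied, all classical rules hold, all cells have length $s$, and all boxes satisfy the condition of Lemma \ref{lm:check}. In that case the number $b$ increases by one modulo $2^s$ from each cell to the next. The number of cells is then a multiple of $2^s$, which is impossible because $n\le\ell^3<s2^s$.

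Now add $-\ell^{-4}$ for each occupied site. For $n\le\ell^3$ and large $\ell$, the vacant state remains the unique ground state, with gap at least $cs^{-4}-1/\ell\geq c'(\log\ell)^{-4}$.

For large $L$, divide the ring into an even number of cells. Let all of them have length $s$, except for one with length in $[s,3s)$. Impose the classical rules, and let the counter increase along the regular cells. Only the exceptional cell and the two boxes containing it can have positive energy. Hence $E_L\le C-L\ell^{-4}$, which is negative for large $L$.

So the ground energy is attained for classical data with at least one occupied site. Interchanging the two colors and the two checking tracks is a symmetry of $H_L$ that changes these data. Therefore $\gamma_L=0$. Dividing the interaction by an absolute constant ensures that $\|h\|\le1$.
\end{proof}

\end{document}
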